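# Beyond the square-root barrier for modular forms modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weakly holomorphic modular form of half-integral weight, nonconstant modulo a prime, has $\gg\sqrt X$ nonzero coefficients up to $X$ modulo that prime. This bound was proposed by Bellaïche, Green and Soundararajan. Unless the reduction is supported on finitely many square classes, the count is at least $\sqrt X\exp(c\log X/\log\log X)$. This applies to the partition function modulo every odd prime. In integral weight we obtain $X^{4/7-o(1)}$, which applies to the $j$-function.

## 1. Introduction

Let $K\subset\mathbb C$ be a number field and $\lambda$ a prime of $\mathcal O_K$ above $\ell$. Let $f=\sum a(n)q^n$, with $a(n)\in\mathcal O_K$, be a weakly holomorphic modular form of weight $k\in\frac12\mathbb Z$ on $\Gamma_1(N)$. If $k\notin\mathbb Z$, we assume $4\mid N$ and use the theta multiplier. Write $\bar f$ for the reduction modulo $\lambda$, and put
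$$\mathcal S(f)=\{n:\bar a(n)\ne0\},\qquad A_f(X)=\#\big(\mathcal S(f)\cap[1,X]\big).$$

### Previous results

In half-integral weight, Bellaïche, Green and Soundararajan [BGS] proved
$$A_f(X)\gg \sqrt X/\log\log X$$
for nonconstant $\bar f$, improving on [OSk, BO]. They proposed the bound $A_f(X)\gg\sqrt X$, which is attained by theta series. It has also been suspected that only forms supported on finitely many square classes come close to this bound (see [Di]). In integral weight, [BGS] point out that they have no lower bound for the $j$-function when $3\le\ell\le11$.

For the partition function $p(n)$ modulo $2$, more is now known. Zheng obtained $\gg\sqrt X$ odd values from work of Ono and Swaminathan [OSw]. Wang [W] then obtained $\gg X^{3/4}/(\log X\log\log X)$ values of each parity. Both arguments rest on congruences special to the prime $2$. For $p(n)$ modulo odd primes, and for general $f$, the bound of [BGS] is to my knowledge the best known.

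### New results

Call $f$ *exceptional* if every nonzero $n\in\mathcal S(f)$ has the form $\pm tx^2$ with $t\mid 2\ell N$. Put
$$\mathcal L(X)=2^{\log X/\log\log X}.$$
Every positive power of $\mathcal L(X)$ grows faster than every power of $\log X$.

**Theorem 1.** *Let $k\in\frac12+\mathbb Z$ and let $\bar f$ be nonconstant.*

1. *If $f$ is exceptional, then $A_f(X)\asymp\sqrt X$.*
2. *Otherwise $A_f(X)\ge\sqrt X\,\mathcal L(X)^{1/8-o(1)}$. If $f$ is holomorphic at the cusps, $1/8$ can be replaced by $1/4$.*

*In particular, $A_f(X)\gg\sqrt X$ always, and $A_f(X)\ll\sqrt X$ holds exactly when $\bar f$ is supported on finitely many square classes.*

**Theorem 2.** *Let $k\in\mathbb Z$ and let $\bar f$ be nonconstant. If $\ell=2$, assume that $f$ is not exceptional. Then*
$$A_f(X)\gg X^{4/7}(\log X)^{-12/7}.$$

**Corollary 3.** *Let $\ell$ be an odd prime.*

1. *$\#\{n\le X:\ell\nmid p(n)\}\ge\sqrt X\,\mathcal L(X)^{1/8-o(1)}$.*
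2. *If $j=\sum c(n)q^n$, then $\#\{n\le X:\ell\nmid c(n)\}\gg X^{4/7}(\log X)^{-12/7}$.*
3. *Let $\ell\ge5$, and let $\mathcal T$ be the set of squarefree $t\ge1$ such that $\ell$ does not divide the class number of $\mathbb Q(\sqrt{-t})$. Then*
$$\sum_{t\in\mathcal T,\ t\le X}t^{-1/2}\ge\mathcal L(X)^{1/4-o(1)}.$$
*Hence, for each $\varepsilon>0$, there are arbitrarily large $X$ with $\#(\mathcal T\cap[1,X])\ge\sqrt X\,\mathcal L(X)^{1/4-\varepsilon}$.*

In part 3, the bound of Kohnen and Ono [KO] is $\#(\mathcal T\cap[1,X])\gg\sqrt X/\log X$, which gives $\gg\log\log X$ for the sum. We improve the unweighted count only along a sequence of $X$. We do not improve Wang's bound for the parity of $p(n)$, and the expected bound $\gg X$ in part 1 remains open.

### Method

The method of [BGS] uses one product of $f$ with a theta series, as in Euler's pentagonal recurrence. Gomez, Ono, Saad and Singh [GOSS] replace Euler's product $\eta^{-1}\cdot\eta$ by the whole family of Rankin–Cohen brackets $[\eta^{-1},\eta]_\nu$. These insert polynomial weights of every degree into the coefficients. The level stays fixed, and the modular weight grows only linearly in $\nu$.

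We use divided-power brackets, which share these features. Modulo $\ell$, the first $R=\ell^r$ brackets then separate the residue classes of exponents modulo $R$. A determinant of brackets is again a modular form, and it vanishes to an impossibly high order if $f$ is too sparse. This is related to the Wronskian arguments of [SV, Ma].

The determinant gives roughly $\sqrt X$ coefficients. To go further, we prescribe the Legendre symbols of $n$ at $\omega$ auxiliary primes. In half-integral weight, each of the $2^\omega$ sign patterns carries its own vector-valued modular form and contributes roughly $\sqrt{X/2^\omega}$ coefficients. We show that all patterns occur, and so gain a factor $2^{\omega/2}$.

For Theorem 2 we apply the determinant to the Hecke translates of $f$. The idea of summing over the Hecke translates of a form with a pole comes from [W].

## 2. Preliminaries

Enlarging $N$, we assume $4\ell\mid N$. Put $\Gamma=\Gamma_1(N)$ and let $\ell^e\,\|\,N$. Extend the $\lambda$-adic valuation to a valuation $v$ of $\overline{\mathbb Q}$, with valuation ring $\mathcal O$ and residue field $\mathbb F$. Put $\mathbb F_0=\mathcal O_K/\lambda$ and $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. The entries of a matrix in $SL_2(\mathbb Z)$ are denoted $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$.

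In weight $k$ put $F|\sigma=\psi_\sigma(\tau)^{-2k}F(\sigma\tau)$, where $\psi_\sigma$ is a fixed square root of $c\tau+d$. For $\sigma\in\Gamma_1(4)$ we choose
$$\psi_\sigma=\theta(\sigma\tau)/\theta(\tau)=\left(\tfrac cd\right)\sqrt{c\tau+d}.$$
This defines an action of $\Gamma_1(4)$, and an action of $SL_2(\mathbb Z)$ up to sign.

A *form* is a weakly holomorphic modular form on a congruence subgroup of $\Gamma_1(4)$ with algebraic coefficients. Each expansion $F|\sigma$ then has coefficients in a number field, with bounded denominators. For a nonzero series $F$ of this kind:

- $v(F)$ is the least valuation of a coefficient;
- $\operatorname{ord}F$ is the least exponent at which that valuation is attained.

Both are additive on products. A form is *integral* if its coefficients lie in $\mathcal O$. We write $\kappa(F)$ for the least $\kappa\ge0$ such that all exponents in all $F|\sigma$ are $\ge-\kappa$.

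We use the following published results.

**(F1)** If $F$ is a form on $\Gamma(L)$, $\ell^r\,\|\,L$ and $\sigma\in\Gamma_0(\ell^r)$, then $v(F|\sigma)=v(F)$. This is [DR, VII, Cor. 3.12], applied to $F^2$ times a power of $\Delta$; see also [ABR, §2].

**(F2)** If $F\neq0$ has weight $k$ on $\Gamma'$, and $\mu(\Gamma')=[SL_2(\mathbb Z):\pm\Gamma']$, then
$$\sum_{\sigma\in\pm\Gamma'\backslash SL_2(\mathbb Z)}\operatorname{ord}(F|\sigma)\le k\mu(\Gamma')/12 .$$
This is Sturm's bound [St] in level one, applied to $\prod_\sigma(F|\sigma)^4$ times a power of $\Delta$. We put $\mu=\mu(\Gamma)$.

**(F3)** [BGS, §§2.2–2.3] Let $f$ be as in §1, with $\bar f$ nonconstant.

- (a) Suppose that $f$ is holomorphic of integral weight, and not exceptional if $\ell=2$. Then there are $u\ge1$ and a set of primes $p$ of positive density with $up\in\mathcal S(f)$.
- (b) Suppose that $k\notin\mathbb Z$. Then there are $u\ge1$ and a set of primes $p$ of positive density such that $up=n+y^2$ for some $n\in\mathcal S(f)$ and $y\in\mathbb Z$.

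### Transformation formulas

Let $\alpha$ be an upper triangular integer matrix with positive diagonal, and let $\sigma\in SL_2(\mathbb Z)$. Write $\alpha\sigma=\sigma'\left(\begin{smallmatrix}A&B\\0&A'\end{smallmatrix}\right)$, where $\sigma'\in SL_2(\mathbb Z)$ and $A>0$ is the gcd of the first column of $\alpha\sigma$. Then
$$(F\circ\alpha)|\sigma=\pm(\alpha_{22}/A')^k\,(F|\sigma')\Big(\frac{A\tau+B}{A'}\Big).\tag{1}$$
In particular $\kappa(F\circ\alpha)\le\kappa(F)\det\alpha$.

If $M$ is prime to $N$ and $\gamma\in\Gamma$ has $M\mid b$, quadratic reciprocity gives
$$F(\tau/M)|\gamma=\left(\tfrac aM\right)^{2k}(F|\gamma')(\tau/M),\qquad\gamma'=\begin{pmatrix}a&b/M\\Mc&d\end{pmatrix}.\tag{2}$$

Finally, let $M\ge1$ be arbitrary, let $F$ be a form on $\Gamma\cap\Gamma_0(L)$, and let $F_r$ be the part of $F$ with exponents $\equiv r\pmod M$. Then
$$F_r|\gamma=F_{a^2r}\qquad\text{for }\gamma\in\Gamma\cap\Gamma_0(L)\cap\Gamma_0(NM^2).\tag{3}$$
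This is the usual twisting computation [Sh]. We have $F_r=M^{-1}\sum_{y\bmod M}e^{-2\pi iry/M}F(\tau+y/M)$ and
$$\left(\begin{smallmatrix}1&y/M\\0&1\end{smallmatrix}\right)\gamma=\gamma_y\left(\begin{smallmatrix}1&d^2y/M\\0&1\end{smallmatrix}\right),$$
where $\gamma_y\in\Gamma\cap\Gamma_0(L)$ has the same symbol $(\frac cd)$ as $\gamma$.

The following consequence is essentially due to Radu [Ra].

**Lemma 4.** *Let $F$ be integral of weight $k$ on $\Gamma$. Let $m$ be squarefree and prime to $N$, let $R$ be a power of $\ell$, and let $n_*\in\mathcal S(F)$ be nonzero and prime to $m$. Then $\mathcal S(F)$ meets at least $c_0R\prod_{p\mid m}\frac{p-1}2$ classes $r\bmod mR$ that satisfy $(\frac rp)=(\frac{n_*}p)$ for all $p\mid m$. Its least element in each of them has absolute value $\ll_{N,k}(1+\kappa(F))(mR)^6$. Here $c_0>0$ depends only on $N$ and the $\ell$-adic valuation of $n_*$.*

*Proof.* Put $M=mR$. By (3) and (F1), $\overline{F_r}\ne0$ whenever $r=a^2n_*$ with $a\equiv1\pmod N$ and $(a,m)=1$. The Chinese remainder theorem and the identity $(1+\ell^e\mathbb Z_\ell)^2=1+2\ell^e\mathbb Z_\ell$ give the stated number of classes.

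Each $F_r$ is a form on $\Gamma_1(NM^2)$, which has index at most $N^2M^4$, and $\kappa(F_r)\le M^2\kappa(F)$. So (F2) gives the upper bound for $\operatorname{ord}F_r$. Also $\operatorname{ord}F_r\ge-\kappa(F)$. ∎

### Hecke operators

For a prime $p\equiv1\pmod N$, let $T_p$ denote $T(p)$ if $k\in\mathbb Z$, and Shimura's $T(p^2)$ otherwise. It preserves integral forms on $\Gamma$. Since $p\equiv1\pmod{4\ell}$, it replaces the reduced coefficient $c(n)$ by
$$c(pn)+c(n/p),\qquad\text{respectively}\qquad c(p^2n)+\left(\tfrac np\right)c(n)+c(n/p^2).\tag{4}$$
We use (4) to define $T_p$ on all of $\mathbb F((q))$.

## 3. A determinant of brackets

Put $\partial=q\,d/dq$ and $x=1/j$. The derivation
$$\vartheta=x\frac d{dx}=\frac{E_4}{E_6}\,\partial$$
commutes with $SL_2(\mathbb Z)$ in weight zero. Fix a power $R$ of $\ell$. For a form $F$ of weight $k$ and $0\le\nu<R$, define
$$\{F\}_\nu=E_6^{2R}\,\theta^{2k}\binom{\vartheta}{\nu}\big(F\theta^{-2k}\big).$$
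The first Rankin–Cohen bracket is $[F,\theta]_1=kF\,\partial\theta-\frac12\theta\,\partial F$, so $\theta^{2k}\partial(F\theta^{-2k})=-2[F,\theta]_1/\theta$. Thus the $\{F\}_\nu$ are divided-power iterates of this bracket.

**Lemma 5.**

1. *$\{F\}_\nu$ is a form of weight $k+12R$, and $\{F\}_\nu|\gamma=\{F|\gamma\}_\nu$ for $\gamma\in\Gamma_1(4)$.*
2. *If $\sigma\in SL_2(\mathbb Z)$ and all exponents of $F|\sigma$ are $\ge\beta$, the same holds for $\{F\}_\nu|\sigma$.*
3. *Let $\ell\nmid M$. If $F=\sum c(n)q^{n/M}$ is integral, so is $\{F\}_\nu$. A matrix in $GL_R(\mathbb F_\ell[[q]])$, independent of $F$, carries the vector $(\overline{\{F\}_\nu})_{\nu<R}$ to*
$$\Big(\sum_{n\equiv s\ (R)}\bar c(n)q^{n/M}\Big)_{s\bmod R}.$$

*Proof.* The function $\theta$ has no zeros in the upper half-plane, and $E_6^{2R}$ clears the poles created by $\vartheta^\nu$. Moreover $\vartheta$ commutes with $SL_2(\mathbb Z)$ and does not lower exponents. This proves parts 1 and 2.

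As a differential operator,
$$\{\cdot\}_\nu=\sum_{i\le\nu}b_{\nu i}(q)\binom\partial i,\qquad b_{\nu i}\in\mathbb Q[[q]],\qquad b_{\nu\nu}=E_6^{2R}(E_4/E_6)^\nu .$$
It preserves $q^n\mathbb Z[[q]]=x^n\mathbb Z[[x]]$, because $\binom\vartheta\nu x^n=\binom n\nu x^n$. Applying it successively to $1,q,\dots,q^\nu$ shows that every $b_{\nu i}$ lies in $\mathbb Z[[q]]$. Hence $(b_{\nu i})\in GL_R(\mathbb Z[[q]])$.

The operator $\binom\partial i$ multiplies $q^{n/M}$ by the $\ell$-integer $\binom{n/M}i$. By Lucas's theorem, the functions $y\mapsto\binom yi\bmod\ell$ on $\mathbb Z_\ell$, for $i<R$, have period $R$. Their matrix of values at $0,\dots,R-1$ is unitriangular. So they form a basis of the functions $\mathbb Z/R\to\mathbb F_\ell$, and part 3 follows. ∎

**Proposition 6.** *Let $m$ be prime to $N$, and let $\varrho:SL_2(\mathbb Z/m)\to GL_D(\mathcal O)$ be a homomorphism. Let $\mathbf g$ be a column vector of integral forms $g_i=\sum_nc_i(n)q^{n/m}$ of weight $k$, such that*
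$$\mathbf g|\gamma=\varrho(\gamma)\mathbf g\quad(\gamma\in\Gamma),\qquad\kappa(g_i)\le\kappa .$$
*Let $R$ be a power of $\ell$. Call a pair $(i,s)$, with $1\le i\le D$ and $s\in\mathbb Z/R$, a cell. Let $n(i,s)$ be the least $n\equiv s\pmod R$ with $\bar c_i(n)\ne0$, or $\infty$ if there is none.*

*Suppose that $H\ge Nm$, and that there are $J\ge1$ cells whose values $n(i,s)$ are distinct and lie in $[-H,H]$. Then at least $J/4-1$ cells satisfy*
$$n(i,s)\le C\,mJ\,(R+\kappa\log H)\log H,$$
*where $C$ depends only on $N$ and $k$.*

*Proof.* **Step 1: an auxiliary prime.** By Chebyshev's bound there is $y\ll J\log H$ such that
$$\sum_{Q\le y,\ Q\nmid Nm}\log Q\ge2J\log H,$$
where $Q$ runs over primes. Let $e(Q)$ be the number of pairs among the $J$ given values that are congruent modulo $Q$. Then
$$\sum_Qe(Q)\log Q\le\tbinom J2\log(2H)\le J^2\log H.$$
So some prime $Q\nmid Nm$ with $Q\ll J\log H$ has $e(Q)\le J/2$. Deleting one member of each congruent pair, we find $\rho=\lceil J/2\rceil$ cells whose values are pairwise incongruent modulo $Q$. In particular $\rho\le Q$. Put $M=mQ$.

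**Step 2: the matrix.** Put $\mathbf h(\tau)=\mathbf g(\tau/Q)$ and $\Gamma_Q=\{\gamma\in\Gamma:Q\mid b\}$. Let $\varrho'$ be $\varrho$ composed with the automorphism
$$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\left(\begin{smallmatrix}a&b/Q\\Qc&d\end{smallmatrix}\right)$$
of $SL_2(\mathbb Z/m)$. By (2), $\mathbf h|\gamma=(\frac aQ)^{2k}\varrho'(\gamma)\mathbf h$ for $\gamma\in\Gamma_Q$.

For $\delta\in\Gamma$ put $\mathbf h_\delta=\varrho'(\delta)^{-1}\,\mathbf h|\delta$. This vector is integral by (F1). Up to sign it depends only on the coset $\Gamma_Q\delta$, and
$$\mathbf h_\delta|\gamma=\varrho'(\gamma)\mathbf h_{\delta\gamma}\qquad(\gamma\in\Gamma).$$
The cosets correspond, through their top rows, to the points of $\mathbb P^1(\mathbb F_Q)$. As representatives take $\left(\begin{smallmatrix}1&mb\\0&1\end{smallmatrix}\right)$ for $0\le b<Q$, and one further matrix $\delta_\infty$.

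Let $\mathbf B$ be the $DR\times(Q+1)$ matrix with entry $\{h_{\delta,i}\}_\nu$ in row $(i,\nu)$ and column $\delta$. Its entries are integral forms of weight $k+12R$ on $\Gamma'=\Gamma\cap\Gamma(M)$. For $\gamma\in\Gamma$, Lemma 5 gives
$$\mathbf B|\gamma=U_\gamma\mathbf BV_\gamma,\tag{5}$$
where $U_\gamma=\varrho'(\gamma)\otimes1$ and $V_\gamma$ is a signed permutation matrix.

Let $\Omega$ be the least $q$-order of a $\rho\times\rho$ minor of $\overline{\mathbf B}$. By the Cauchy–Binet formula, $\Omega$ is unchanged by invertible row and column operations over $\mathbb F[[q^{1/M}]]$.

**Step 3: $\Omega$ is finite.** Apply Lemma 5(3) to the rows, and the finite Fourier transform to the first $Q$ columns. This turns $\overline{\mathbf B}$ into a matrix $\mathbf B'$ whose rows are indexed by cells and whose columns are indexed by $\mathbb Z/Q\cup\{\infty\}$. Its entry in row $(i,s)$ and column $u\ne\infty$ is
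$$\sum_{n\equiv s\ (R),\ \ n\equiv u\ (Q)}\bar c_i(n)\,q^{n/M}.\tag{6}$$
Take the $\rho$ cells from Step 1 and the corresponding columns $u=n(i,s)\bmod Q$. In each row of this square submatrix, the diagonal entry has strictly smaller order than all other entries. Its determinant is therefore nonzero.

**Step 4: an upper bound for $\Omega$.** Choose a $\rho\times\rho$ minor $W$ of $\mathbf B$ with $\overline W\ne0$. It has weight $\rho(k+12R)$ on $\Gamma'$. For $\gamma\in\Gamma$, (F1) gives $v(W|\gamma)=0$, and (5) shows that $W|\gamma$ is an $\mathcal O$-linear combination of minors. Hence
$$\operatorname{ord}(W|\gamma)\ge\Omega\qquad(\gamma\in\Gamma).$$

Now let $\sigma\in SL_2(\mathbb Z)$ be arbitrary. There is exactly one column $\delta$ with $Q\mid(\delta\sigma)_{11}$. By (1) and Lemma 5(2), that column of $\mathbf B|\sigma$ has exponents $\ge-\kappa Q$, and all other columns have exponents $\ge-\kappa/Q$. Hence
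$$\operatorname{ord}(W|\sigma)\ge-2\kappa Q .$$
In (F2) for $W$, a proportion $1/\mu$ of the cosets is represented by elements of $\Gamma$. Therefore
$$\Omega\le\mu\big(\rho(k+12R)/12+2\kappa Q\big).\tag{7}$$

**Step 5: a lower bound for $\Omega$.** Let $Y>0$, and suppose that fewer than $J/4-1$ cells have $n(i,s)\le Y$. Consider a term in the expansion of a $\rho\times\rho$ minor of $\mathbf B'$. At least $\rho/2$ of its factors lie outside the rows of these cells and outside column $\infty$. By (6), each such factor has order greater than $Y/M$. The other factors have total order at least $-2\kappa Q$. Thus
$$\Omega\ge\frac{\rho Y}{2M}-2\kappa Q .$$
Comparing with (7), we get
$$Y\ll mQ\,(R+\kappa Q/\rho)\ll mJ\,(R+\kappa\log H)\log H .$$
This proves the proposition. ∎

## 4. Sign patterns and vector-valued forms

Let $m$ be squarefree and prime to $N$. Let $I_m$ be the $\mathcal O$-module generated by symbols $[x,y]$, one for each primitive vector in $(\mathbb Z/m)^2$, with the relations
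$$[tx,ty]=\left(\tfrac tm\right)^{2k}[x,y]\qquad(t\in(\mathbb Z/m)^\times).$$
It is free, and $SL_2(\mathbb Z/m)$ acts on it on the right. The Chinese remainder theorem gives $I_m=\bigotimes_{p\mid m}I_p$.

Let $h=\sum c(n)q^n$ be integral of weight $k$ on $\Gamma^*=\Gamma\cap\Gamma_0(L)$, where $L$ is prime to $Nm$. This group surjects onto $SL_2(\mathbb Z/m)$. By (2) and (F1), the rule
$$\Phi_h([1,0]\gamma)=h(\tau/m)|\gamma\qquad(\gamma\in\Gamma^*)$$
defines an equivariant linear map from $I_m$ to integral forms. By (1), these forms have $\kappa\le m\kappa(h)$. By (F1), the kernel of the reduced map $\overline\Phi_h$ is stable under $SL_2(\mathbb Z/m)$. Put
$$e_r=\frac1m\sum_{b\bmod m}e^{-2\pi irb/m}[1,b],\qquad\text{so that}\qquad\Phi_h(e_r)=\sum_{n\equiv r\ (m)}c(n)q^{n/m}.$$

For $m=p$ prime, the $e_r$ and $w=[0,1]$ form a basis of $I_p$. If moreover $p\equiv1\pmod N$, then
$$\Phi_h(w)=p^kh(p\tau).\tag{8}$$
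To see this, take $\gamma\in\Gamma^*$ with top row $\equiv(0,1)\pmod p$. Then $(\gamma\tau)/p=\gamma_1(p\tau)$, where $\gamma_1=\left(\begin{smallmatrix}a/p&b\\c&pd\end{smallmatrix}\right)\in\Gamma^*$. Since $c\equiv-1\pmod p$, we have $\psi_{\gamma_1}(p\tau)/\psi_\gamma(\tau)=(\frac cp)\sqrt p=\sqrt p$.

A *pattern* modulo $m$ is a family of signs $\epsilon=(\epsilon_p)_{p\mid m}$. An integer $n$ *has pattern* $\epsilon$ if $(\frac np)=\epsilon_p$ for all $p\mid m$. The next lemma is an integral version of the classical splitting of the quadratic principal series of $SL_2(\mathbb F_p)$.

**Lemma 7.** *Let $\ell$ be odd and $k\notin\mathbb Z$. Then $I_m=\bigoplus_\epsilon I_m^\epsilon$, where each $I_m^\epsilon$ is stable under $SL_2(\mathbb Z/m)$ and free of rank $\prod_{p\mid m}\frac{p+1}2$. The $\prod_{p\mid m}\frac{p-1}2$ vectors $e_r$ with $r$ of pattern $\epsilon$ are part of a basis of $I_m^\epsilon$, and their translates span it.*

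*Proof.* Write $e^{2\pi i/m}=\prod_{p\mid m}\zeta_p$, with $\zeta_p$ a primitive $p$-th root of unity. Then $e_r$ is the tensor product of the vectors $\frac1p\sum_b\zeta_p^{-rb}[1,b]$. So it suffices to treat $I_p$, with $e_r$ defined using an arbitrary primitive root $\zeta_p$.

The Gauss sum $G=\sum_t(\frac tp)\zeta_p^t$ is a unit of $\mathcal O$. Define an equivariant endomorphism of $I_p$ by
$$\iota[x,y]=\sum_{xy'-yx'=1}[x',y'].$$
Then $\iota[1,b]=w+\sum_t(\frac tp)[1,b+t]$, and
$$\iota e_r=\left(\tfrac rp\right)Ge_r\quad(r\ne0),\qquad\iota e_0=w,\qquad\iota w=G^2e_0 .$$
Let $I_p^\epsilon$ be the $\epsilon G$-eigenspace. It has a basis consisting of the $e_r$ with $(\frac rp)=\epsilon$ and the vector
$$z_\epsilon=e_0+\epsilon G^{-1}w .$$
As $2$ is a unit, $I_p=I_p^+\oplus I_p^-$.

Choose $\gamma$ with $[1,0]\gamma=w$, and $r$ with $(\frac rp)=\epsilon$. The coefficient of $w$ in $e_r\gamma\in I_p^\epsilon$ is the unit $1/p$. So $z_\epsilon$ lies in the span of $e_r\gamma$ and the $e_{r'}$ with $(\frac{r'}p)=\epsilon$. ∎

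Part 3 of the next lemma is a version of congruences of Bruinier [Br]; see also [ABR]. Let $\Pi_p^\epsilon$ denote restriction of a series to the exponents $n$ with $(\frac np)=\epsilon$.

**Lemma 8.** *Let $h$ be integral on $\Gamma^*$, and let $p\nmid NL$ be prime.*

1. *If $\ell$ is odd, $k\notin\mathbb Z$ and $\bar h\ne0$, then $\mathcal S(h)$ contains an integer prime to $p$.*
2. *The same holds if $k\in\mathbb Z$, $p\equiv1\pmod N$ and $\bar h$ is nonconstant.*
3. *If $\ell$ is odd, $k\notin\mathbb Z$, $p\equiv1\pmod N$ and $\Pi_p^\epsilon\bar h=0$, then $(T_p+2\epsilon)\bar h=0$.*

*Proof.* In parts 1 and 2, suppose that $\overline\Phi_h(e_r)=0$ for all $r\neq0$. In part 1, Lemma 7 gives $\overline\Phi_h=0$, so $\bar h=0$. In part 2, $\overline\Phi_h$ kills $[1,1]-[1,0]$. Since $SL_2(\mathbb F_p)$ is doubly transitive on $\mathbb P^1(\mathbb F_p)$, it also kills $w-[1,0]$. By (8), $\bar h(q^p)=\bar h(q^{1/p})$, so $\bar h$ is constant.

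In part 3, Lemma 7 gives $\overline\Phi_h(z_\epsilon)=0$. Here $G=\sqrt p$ and $p^{k-1/2}\equiv1$, so (8) gives
$$\bar c(pn)=-\epsilon\,\bar c(n/p)\qquad\text{for all }n.$$
Thus $\bar c(p^2n)=-\epsilon\bar c(n)$. We also have $(\frac np)\bar c(n)+\bar c(n/p^2)=-\epsilon\bar c(n)$: for $p\nmid n$ by hypothesis, and for $p\mid n$ by the displayed relation. Now apply (4). ∎

## 5. All patterns occur

Let $h$ be integral on $\Gamma$. By (F1), $h|\sigma$ is integral for $\sigma\in\Gamma_0(\ell^e)$.

- Call $h$ *polar* if $\overline{h|\sigma}$ has a negative exponent for some $\sigma\in\Gamma_0(\ell^e)$.
- Call $h$ *tame* if it is not polar and $h|\sigma$ has no negative exponent for any $\sigma\notin\Gamma_0(\ell^e)$.

A polar form has nonzero reduction, by (F1).

As in [Tr], we remove poles with an eta quotient. The form $E=\Delta(\tau)^{\ell^e}/\Delta(\ell^e\tau)$ is holomorphic on $\Gamma_0(\ell^e)$ and satisfies $\bar E=1$. The expansion $E|\sigma$ starts at the exponent $\ell^e-(c,\ell^e)^2/\ell^e$, which is positive for $\sigma\notin\Gamma_0(\ell^e)$. So if $h$ is not polar, then $hE^r$ is tame for large $r$ and has the same reduction as $h$.

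For $k>0$, let $\mathcal H_k$ be the space of those series in $\mathbb F_0[[q]]$ that are reductions of tame forms of weight $k$. If $h$ is tame and $\bar h\ne0$, then $\operatorname{ord}(h|\sigma)\ge0$ for every $\sigma$, by (F1) and the definition. So (F2) gives $\operatorname{ord}h\le k\mu/12$, and
$$\dim_{\mathbb F_0}\mathcal H_k\le k\mu/12+1.\tag{9}$$

**Lemma 9.** *Let $p\equiv1\pmod N$. If $h$ is tame, so is $T_ph$. If $h$ is polar, so is $(T_p+t)h$ for every $t\in\mathcal O$. If $k\in\mathbb Z$, then $\kappa(T_ph)\le p\kappa(h)$.*

*Proof.* Let $P=p$ in integral weight and $P=p^2$ otherwise. We have $T_ph=\sum_\alpha u_\alpha\,h\circ\alpha$ with $u_\alpha\in\mathcal O^\times$. Here $\alpha$ runs over upper triangular representatives of the primitive integer matrices of determinant $P$, modulo $SL_2(\mathbb Z)$ on the left. We may choose every $\alpha\equiv1\pmod N$.

For $\sigma\in SL_2(\mathbb Z)$ we have $\alpha\sigma=\sigma_\alpha\alpha'$, where $\alpha\mapsto\alpha'$ permutes the representatives and $\sigma_\alpha\equiv\sigma\pmod N$. By (1),
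$$(T_ph)|\sigma=\sum_\alpha u'_\alpha\,(h|\sigma)\circ\alpha,\qquad u'_\alpha\in\mathcal O^\times .$$
Exactly one $\alpha$ multiplies exponents by $P$. The others multiply them by positive numbers at most $1$. In particular, if $\overline{h|\sigma}$ has order $\beta<0$, then the reduction of $((T_p+t)h)|\sigma$ has order $P\beta$. All three claims follow. ∎

**Proposition 10.** *Let $\ell$ be odd, $k\notin\mathbb Z$, and $f$ not exceptional. For all large $z$ there is a set $\mathcal P$ of $\gg z/\log z$ primes in $[z,2z]$ with the following property. If $m$ is a product of distinct primes of $\mathcal P$, then $\mathcal S(f)$ contains an integer of every pattern modulo $m$.*

*Proof.* All primes in $\mathcal P$ will be $\equiv1\pmod N$. Suppose that a pattern $\epsilon$ modulo $m$ is missing from $\mathcal S(f)$. We claim that for every factorization $m=m_1m_2$,
$$\prod_{p\mid m_1}\Pi_p^{\epsilon_p}\prod_{p\mid m_2}(T_p+2\epsilon_p)\,\bar f=0.\tag{10}$$
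For $m_2=1$ this is the assumption. To move a prime $p$ from $m_1$ to $m_2$, omit $\Pi_p^{\epsilon_p}$ from the left side. By (3), what remains is the reduction of an integral form on $\Gamma\cap\Gamma_0((m_1/p)^2)$. Apply Lemma 8(3) to it, and note that $T_p$ commutes with the operators at the other primes. This proves (10).

If $f$ is polar, then (10) with $m_1=1$ contradicts Lemma 9. In this case we take all primes $p\equiv1\pmod N$ in $[z,2z]$.

Otherwise, after multiplying by a power of $E$, we may assume that $f$ is tame of weight $k>0$. The set $\mathcal H=\mathcal H_k$ is finite by (9), and stable under the $T_p$ by Lemma 9 and (4).

As $f$ is not exceptional, there are a positive $n_1\in\mathcal S(f)$ and a prime $p_0\nmid N$ dividing $n_1$ to an odd power. By Lemma 8(1), each nonzero $\bar h\in\mathcal H$ has an exponent $n_h>0$ prime to $p_0$. By quadratic reciprocity, there is a reduced residue class of primes $p\equiv1\pmod N$ on which
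$$\left(\tfrac{n_1}p\right)=-1,\qquad\left(\tfrac{n_h}p\right)=+1\quad\text{for all nonzero }\bar h\in\mathcal H.\tag{11}$$
There are only finitely many maps $\mathcal H\to\mathcal H$. So we can choose a set $\mathcal P$ of $\gg z/\log z$ primes of this class in $[z,2z]$, such that all $T_p$ with $p\in\mathcal P$ act on $\mathcal H$ as the same operator $T$.

Suppose that $\epsilon$ is missing. Let $S_\pm=\{p\mid m:\epsilon_p=\pm1\}$ and $\Pi_\pm=\prod_{p\in S_\pm}\Pi_p^\pm$. Both sets are nonempty by (11). Two cases of (10) are
$$\Pi_+(T-2)^{|S_-|}\bar f=0,\qquad\Pi_-(T+2)^{|S_+|}\bar f=0 .$$
By (11), $\Pi_+$ is injective on $\mathcal H$. Hence $(T-2)^{|S_-|}\bar f=0$. Since $\ell$ is odd, there is then a polynomial $U$ over $\mathbb F_\ell$ with
$$\bar f=U(T)(T+2)^{|S_+|}\bar f .$$
Realize $U(T)$ as $U(T_p)$ for some $p\in S_+$. This operator commutes with $\Pi_-$, so $\Pi_-\bar f=0$. But $\Pi_-\bar f$ has a nonzero coefficient at $n_1$, a contradiction. ∎

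## 6. Proofs of the main results

For Theorem 2 and Theorem 1(2) we first normalize $f$. Choose a nonzero $n_1\in\mathcal S(f)$. If $f$ is not exceptional, choose it so that some prime $p_0\nmid N$ divides it to an odd power. Take $r$ with $\ell^r\nmid n_1$. Replace $f$ by its part with exponents $\equiv n_1\pmod{\ell^r}$, and $N$ by $N\ell^{2r}$.

This preserves the hypotheses and does not increase $A_f$. Now all elements of $\mathcal S(f)$ have the same finite $\ell$-adic valuation. So $c_0$ is a fixed constant in every use of Lemma 4 below.

### Proof of Theorem 2

**Case 1: $f$ is polar.** Let $P$ be large, let $p\in[P,2P]$ be a prime with $p\equiv1\pmod N$, and put $g=T_pf$. By Lemma 9, $\bar g\ne0$ and $\kappa(g)\ll P$. By (4), the elements of $\mathcal S(g)$ have the same $\ell$-adic valuation as $n_1$. So $\bar g$ is nonconstant, and by Lemma 8(2) it has an exponent prime to $p$.

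Choose a power $R$ of $\ell$ with $R\asymp P^2\log P$. Apply Proposition 6, with $m=p$, to the images under $\Phi_g$ of the basis $e_0,\dots,e_{p-1},w$. Here $\kappa\ll P^2$. By Lemma 4 we may take $J\asymp PR$ and $H=P^{O(1)}$.

Only $2R=o(J)$ cells belong to $e_0$ or $w$. The other cells are distinct residue classes modulo $pR$, consisting of integers prime to $p$. We therefore obtain $\gg P^3\log P$ integers $n\le C'P^6(\log P)^3$ with $p\nmid n$ and $n\in\mathcal S(g)$. By (4) they satisfy $pn\in\mathcal S(f)$, so they are positive when $P$ is large.

There are $\gg P/\log P$ choices of $p$. Each product $pn$ has at most seven prime factors that are $\ge P$. Hence
$$A_f\big(2C'P^7(\log P)^3\big)\gg P^4,$$
which gives the stated bound.

**Case 2: $f$ is not polar.** We may assume that $f$ is tame of weight $k>0$. For large $k'$, the space $M_{k'}(\Gamma)$ has dimension $k'\mu/12+O(1)$ and a basis with integer coefficients. So, by (9), the reductions of holomorphic forms with coefficients in $\mathcal O_K$ form a subgroup of $\mathcal H_{k'}$ of index at most some $B$ independent of $k'$.

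Put $t=|\mathbb F_0|$. Choose $B+1$ values of $i$ for which the weights $kt^i$ are congruent modulo the weight of $E$. Multiplying the forms $f^{t^i}$ by suitable powers of $E$, we see that the series $\bar f(q^{t^i})$ lie in a common $\mathcal H_{k'}$. Hence for some $i\ne i'$ there is a holomorphic form $h$ with coefficients in $\mathcal O_K$ such that
$$\bar h=\bar f(q^{t^i})-\bar f(q^{t^{i'}}).$$
By the normalization, the two terms have disjoint supports. So $\bar h$ is nonconstant, and $h$ is not exceptional if $f$ is not. Now (F3)(a) gives
$$2A_f(X)\ge A_h(X)\gg X/\log X.\qquad∎$$

### Proof of Theorem 1(2)

If $\ell=2$, apply Theorem 2 to $f\theta$, which has the same reduction as $f$. So let $\ell$ be odd.

Put $\beta=1/2$ if $f$ is holomorphic at the cusps, and $\beta=1/4$ otherwise. For large $X$ put
$$z=\log X\log\log X,\qquad\omega=\Big\lfloor\frac{\log(X^\beta/\log X)}{\log2z}\Big\rfloor=(\beta+o(1))\frac{\log X}{\log\log X}.$$
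The set $\mathcal P$ of Proposition 10 has $\gg\log X$ elements. Let $m$ be a product of $\omega$ of them. Then $m\le X^\beta/\log X$ and $\sum_{p\mid m}1/p=o(1)$. Hence
$$D_0:=\prod_{p\mid m}\frac{p-1}2\sim\frac m{2^\omega},\qquad D_1:=\prod_{p\mid m}\frac{p+1}2\sim D_0 .$$

Let $C_1$ be a large constant, and let $R$ be the largest power of $\ell$ with
$$C_1m^2R^2\,2^{-\omega}\log X\le X .$$
Then $mR\asymp(2^\omega X/\log X)^{1/2}$. For large $X$ we also have $R\ge\kappa(f)\,m\log X$. This is trivial if $\beta=1/2$, since then $\kappa(f)=0$. If $\beta=1/4$, it follows from $R\gg m(\log X)^{3/2}$.

Fix a pattern $\epsilon$ modulo $m$. Apply Proposition 6 to the images under $\Phi_f$ of the basis of $I_m^\epsilon$ from Lemma 7, with $\kappa=m\kappa(f)$. By Proposition 10 and Lemma 4, we may take $J=\lfloor c_0D_0R\rfloor$ and $H=X^7$. So at least $J/4-1$ cells satisfy
$$n(i,s)\le56\,C\,mJR\log X\le X,$$
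provided $C_1\ge56\,Cc_0$.

Only $(D_1-D_0)R=o(J)$ cells belong to basis vectors other than the $e_r$. The remaining cells are distinct residue classes modulo $mR$ of pattern $\epsilon$. Also, $\mathcal S(f)$ has only finitely many nonpositive elements. Thus $\mathcal S(f)\cap[1,X]$ contains $\gg D_0R$ integers of pattern $\epsilon$, uniformly in $\epsilon$. Summing over the $2^\omega$ patterns gives
$$A_f(X)\gg2^\omega D_0R\gg mR\gg\frac{\sqrt X\;2^{\omega/2}}{\sqrt{\log X}}=\sqrt X\,\mathcal L(X)^{\beta/2-o(1)}.\qquad∎$$

### Proof of Theorem 1(1)

The upper bound is immediate. For the lower bound we use the sieve argument of [BGS], which loses nothing when there are finitely many square classes.

By (F3)(b), there are $\gg X/\log X$ primes $p$ with $X^{1/4}<p\le X/u$ and $up=n+y^2$ for some $n\in\mathcal S(f)$. The finitely many $n\le0$ account for $O(\sqrt X)$ of them.

Fix $n=tx^2\in[1,X]$, where $t\mid2\ell N$. For a prime $r\le X^{1/4}$ with $r\nmid2ut$, the integer $y$ avoids $1+(\frac{-t}r)$ classes modulo $r$ if $r\nmid x$, and one class if $r\mid x$. The product $\prod_r(1-(\frac{-t}r)/r)$ converges. So the upper bound sieve [HR, Theorem 2.2] leaves
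$$\ll\frac{\sqrt X}{\log X}\cdot\frac x{\varphi(x)}$$
values of $y$. Sum over $n$, and use the Cauchy–Schwarz inequality with $\sum_{x\le\sqrt X}(x/\varphi(x))^2\ll\sqrt X$. This gives
$$\frac X{\log X}\ll\frac{\sqrt X}{\log X}\,A_f(X)^{1/2}X^{1/4},$$
so $A_f(X)\gg\sqrt X$. ∎

### Proof of Corollary 3

1. The form $1/\eta(24\tau)=\sum p(n)q^{24n-1}=q^{-1}+q^{23}+2q^{47}+\cdots$ has weight $-1/2$ on $\Gamma_1(576)$. It is not exceptional: use the exponent $23$ if $\ell\ne23$, and $47$ if $\ell=23$. Apply Theorem 1(2).

2. Apply Theorem 2 to $j=q^{-1}+\cdots$.

3. The holomorphic form $\theta^3=\sum r_3(n)q^n$ is not exceptional, because $r_3(3)=8$. By Gauss's three-squares formula, $r_3(tx^2)$ is a multiple of the class number of $\mathbb Q(\sqrt{-t})$. Hence
$$A_{\theta^3}(X)\le\sqrt X\sum_{t\in\mathcal T,\ t\le X}t^{-1/2},$$
and Theorem 1(2) gives the first claim. If the second claim failed for some $\varepsilon\in(0,1/4)$, partial summation would bound the sum by $O(\mathcal L(X)^{1/4-\varepsilon}\log X)$, contradicting the first. ∎
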